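\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\N}{\mathcal{L}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\smax}{s_{\max}}
\DeclareMathOperator{\tr}{tr}

\title{The robust sensitivity conjecture and sharp Fourier tail bounds via closed walks and random parallelepipeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

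\begin{document}
\maketitle

\begin{abstract}
The number $s_f$ of pivotal coordinates of a Boolean function and the size of its spectral sample have the same first two moments. Gopalan, Servedio, Tal and Wigderson conjectured that every moment of the latter is bounded by a constant times the same moment of the former. We prove this robust sensitivity conjecture. For $f:\{0,1\}^n\to\{-1,1\}$ and every real $q\ge1$, we show that
$$
\sum_{S\subseteq[n]}|S|^q\hat f(S)^2\le\left(\frac{Cq}{\log(q+1)}\right)^q\E[s_f^q],
$$
which is best possible up to the universal constant $C$. We also compare the tails of the two distributions in both directions. The proof writes a top Fourier coefficient as a signed count of closed walks along pivotal edges, and counts these walks on a random parallelepiped.

As a consequence, a function of maximum sensitivity $s\ge1$ satisfies
$$
\sum_{|S|\ge Ls}\hat f(S)^2\le L^{-cL}\qquad(L\ge1).
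$$
This improves the exponential decay obtained by the same authors and is optimal up to the constant $c$.

\vspace{10pt}
\noindent\textbf{Keywords:} Sensitivity, Spectral sample, Pivotal coordinates, Fourier tails, Level inequalities

\vspace{10pt}
\noindent\textbf{Mathematics Subject Classification:} 06E30; 42C10; 60C05
\end{abstract}

\section{Introduction}

A recurring problem in discrete Fourier analysis is to decide, from combinatorial information about a Boolean function, on which levels its Fourier weight lies. At the bottom of the spectrum this is the role of the level inequalities of Talagrand~\cite{Talagrand1996} and Keller and Kindler~\cite{KK2013}, which underlie results on correlation and noise sensitivity~\cite{BKS1999}. Chang, Li, Wang and Wang~\cite{CLWW2026} recently gave short proofs of such inequalities through discrete Riesz transforms. The upper part of the spectrum is tied to the number of pivotal coordinates. For example, Eldan, Kindler, Lifshitz and Minzer~\cite{EKLM2025} deduce the isoperimetric inequalities of Talagrand and of Eldan and Gross~\cite{EG2022} by bounding Fourier tails in terms of a low moment of this number. Here we study the relation for all moments of order at least one.

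We equip $\{0,1\}^n$ with the uniform measure, and a \emph{Boolean function} is a map $f:\{0,1\}^n\to\{-1,1\}$. Write $\chi_S(x):=(-1)^{\sum_{i\in S}x_i}$ and $\hat f(S):=\E[f\chi_S]$. The \emph{spectral sample} $\Sp_f$ is the random subset of $[n]$ with $\PP[\Sp_f=S]=\hat f(S)^2$. A coordinate $i$ is \emph{pivotal} at $x$ if $f(x)\ne f(x\oplus e_i)$, and in that case we also call the edge $\{x,x\oplus e_i\}$ pivotal. We put
$$
s_f(x):=\#\{i:f(x)\ne f(x\oplus e_i)\},\qquad \smax(f):=\max_xs_f(x).
$$
The following identities are classical:
\begin{equation}\label{eq:two-moments}
\E|\Sp_f|=\E[s_f],\qquad \E|\Sp_f|^2=\E[s_f^2].
\end{equation}
They are the starting point of the analogy between the spectral sample and the pivotal set, which is prominent in the study of percolation~\cite{GPS2010}. They do not extend to higher moments. At the other extreme, the largest values of $|\Sp_f|$ and $s_f$ are polynomially related. One direction is due to Nisan and Szegedy~\cite{NS1994}, and the other is Huang's solution of the sensitivity conjecture.

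\begin{theorem}[Huang~\cite{Huang2019}]\label{thm:huang}
Every Boolean function satisfies $\deg(f)\le\smax(f)^2$.
\end{theorem}

Although the exponent $2$ cannot be lowered, nearly all the Fourier weight lies on levels of order $\smax(f)$.

\begin{theorem}[Gopalan, Servedio, Tal and Wigderson~\cite{GSTW2016}]\label{thm:gstw}
There are universal constants $c,C>0$ such that, for every nonconstant Boolean function $f$ and every $L\ge1$,
$$
\sum_{|S|\ge L\smax(f)}\hat f(S)^2\le Ce^{-cL}.
$$
\end{theorem}

Both theorems become vacuous if a single input has sensitivity $n$. The authors of Theorem~\ref{thm:gstw} therefore proposed a robust version of the sensitivity conjecture, in which the maximum is replaced by an average.

\begin{conj}[Robust sensitivity conjecture~\cite{GSTW2016}]\label{conj:robust}
For every integer $k\ge1$ there is a constant $a_k$ such that every Boolean function satisfies $\E|\Sp_f|^k\le a_k\E[s_f^k]$.
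\end{conj}

We prove the conjecture for all real exponents, with constants of the optimal order. Throughout, $\|Y\|_q:=(\E|Y|^q)^{1/q}$ and
$$
\Lambda(q):=\frac{q}{\log(q+1)}.
$$
The letters $c,C$ denote positive universal constants, which may change from line to line.

\begin{theorem}[Equivalence of moments]\label{thm:main}
Let $f$ be a Boolean function and let $q\ge1$ be real. Then
\begin{equation}\label{eq:main}
\frac1{20q}\,\|s_f\|_q\le\bigl\||\Sp_f|\bigr\|_q\le C\Lambda(q)\,\|s_f\|_q.
\end{equation}
More generally, let $\Phi:[0,\infty)\to[0,\infty)$ satisfy $\Phi(0)=0$, with $\Phi(y)/y$ non-decreasing and $\Phi(y)/y^q$ non-increasing. Then
\begin{equation}\label{eq:main-Phi}
(20q)^{-q}\,\E\Phi(s_f)\le\E\Phi(|\Sp_f|)\le\bigl(C\Lambda(q)\bigr)^q\,\E\Phi(s_f).
\end{equation}
\end{theorem}

\begin{remark}
The main content of Theorem~\ref{thm:main} is the upper bound. In terms of the discrete gradient and the number operator, \eqref{eq:main} compares $\|\nabla f\|_{2q}^{2q}$ with $\|\N^{q/2}f\|_2^2$. For $q>1$ the upper bound fails for general bounded functions, as $\varepsilon\chi_{[n]}$ shows. The lower bound is the moment analogue of the Nisan--Szegedy inequality (see also~\cite{GSTW2016}). For fixed $q$ it is an inequality of Gagliardo--Nirenberg type, closely related to Lust-Piquard's estimate for the Riesz transforms~\cite{LustPiquard1998}, and we claim no novelty for that qualitative statement.
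\end{remark}

We deduce Theorem~\ref{thm:main} from a comparison that holds separately at every scale $t$.

\begin{theorem}[Comparison of tails]\label{thm:tails}
Let $f$ be a Boolean function, let $r\ge1$ be an integer, and let $t>0$. Then
\begin{align}
\sum_{|S|\ge t}|S|\hat f(S)^2&\le C^r\,\E\left[s_f\min\left\{1,\frac{\Lambda(r)s_f}{t}\right\}^r\right],\label{eq:tail-upper}\\
\E\bigl[s_f\one_{\{s_f\ge t\}}\bigr]&\le4\sum_{S\subseteq[n]}|S|\hat f(S)^2\min\left\{1,\frac{20r|S|}{t}\right\}^{2r}.\label{eq:tail-lower}
\end{align}
\end{theorem}

Inputs of very high sensitivity enter \eqref{eq:tail-upper} only through their contribution to the total influence $\E[s_f]$. The inequality thus remains informative when a few such inputs dominate all higher moments.

\subsection{Fourier tails and level inequalities}

Even for functions of bounded sensitivity, \eqref{eq:tail-upper} goes beyond Theorem~\ref{thm:gstw}.

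\begin{cor}[Sharp Fourier tail]\label{cor:max}
For every nonconstant Boolean function $f$ and every $L\ge1$,
\begin{equation}\label{eq:max}
\sum_{|S|\ge L\smax(f)}\hat f(S)^2\le L^{-cL}.
\end{equation}
In particular, for $0<\varepsilon\le1/10$ there is a polynomial $g$ with $\|f-g\|_2^2\le\varepsilon$ and
$$
\deg(g)\le C\smax(f)\,\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}.
$$
\end{cor}

A second application is an $\ell_1$ Level-$k$ inequality, together with a switching lemma for the degree. Bounds of this kind appear in~\cite{GSTW2016} with $\smax(f)^k$ in place of $\E[s_f^k]$ and without the logarithmic gain.

\begin{cor}[A Level-$k$ inequality]\label{cor:level}
For every Boolean function $f$ and every integer $k\ge1$,
$$
\sum_{|S|=k}|\hat f(S)|\le\left(\frac{C}{\log(k+1)}\right)^k\E[s_f^k].
$$
Moreover, let $f'$ be the random restriction of $f$ in which each coordinate independently remains free with probability $\delta$ and is otherwise fixed to a uniform bit. Then
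$$
\PP[\deg(f')=k]\le\left(\frac{C\delta}{\log(k+1)}\right)^k\E[s_f^k].
$$
\end{cor}

Examples built from Hamming codes, of the kind used in~\cite{GSTW2016}, show that the upper bound in \eqref{eq:main} and the tail bound \eqref{eq:max} have the correct order.

\begin{prop}[Sharpness]\label{prop:sharp}
The following statements hold.
\begin{enumerate}
\item[(i)] For every $q\ge1$, some nonconstant Boolean function satisfies $\||\Sp_f|\|_q\ge c\Lambda(q)\|s_f\|_q$.
\item[(ii)] If $L\ge4$ is a power of two and $s$ is a positive multiple of $L$, some Boolean function with $\smax(f)=s$ has Fourier weight at least $(2L)^{-2L}$ on level $Ls$.
\item[(iii)] For $0<q<1$, the ratio $\E[s_f^q]/\E|\Sp_f|^q$ is unbounded.
\end{enumerate}
\end{prop}

\subsection{Proof overview}

Inequality \eqref{eq:tail-upper} rests on an algebraic step and a probabilistic step.

\medskip\noindent\emph{Closed walks.}
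Let $F$ be a Boolean function on $\{0,1\}^k$. Consider the walks of length $2k$ that use only pivotal edges and use each direction exactly twice. A trace computation with Huang's signed adjacency matrix shows that
$$
2^kk!\,\widehat F([k])=\sum_{\text{walks}}\pm1.
$$
So a function of full degree has at least $k!$ such walks. Counting subcubes through walks is an idea of~\cite{GSTW2016}, where an edge must be pivotal only when its direction is first used. Our walks are closed and pivotal at every step. They can therefore be restarted at their most sensitive vertex, which is what replaces the maximum by a moment.

\medskip\noindent\emph{Random parallelepipeds.}
We apply this to $F(z)=f(x\oplus z_1h_1\oplus\cdots\oplus z_kh_k)$, where $x$ is uniform and $h_1,\dots,h_k$ are independent noise vectors. The Fourier tail of $f$ is controlled by the probability that $F$ has full degree, and we bound this probability by the expected number of walks. The first use of a direction involves a fresh noise vector, so it is unlikely to be pivotal. For the second use there are few choices, unless some vertex of the parallelepiped has many pivotal edges. Balancing these two alternatives produces the factor $k/\log k$. The first and second uses may occur at points of very different sensitivities. Reversing the walk interchanges them, and we count it in the cheaper of its two orientations.

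\medskip\noindent\emph{Organization.}
Section~\ref{sec:prelim} collects the facts we need about the noise semigroup. The walk formula is proved in Section~\ref{sec:walks}, and the estimate for parallelepipeds in Section~\ref{sec:para}. Section~\ref{sec:tails} derives Theorems~\ref{thm:main} and~\ref{thm:tails} and the two corollaries. Section~\ref{sec:sharp} contains the examples and an open question.

\section{Preliminaries}\label{sec:prelim}

\subsection{The gradient and the number operator}

We refer to~\cite{ODonnell2014} for background. For $g:\{0,1\}^n\to\mathbb R$, put
$$
\delta_ig(x):=\frac{g(x)-g(x\oplus e_i)}2,\qquad
\nabla g:=(\delta_1g,\dots,\delta_ng),\qquad
\N g:=\sum_{i=1}^n\delta_ig.
$$
Then $\delta_ig=\sum_{S\ni i}\hat g(S)\chi_S$, so $\N\chi_S=|S|\chi_S$ and
\begin{equation}\label{eq:energy}
\E|\nabla g|^2=\sum_{S\subseteq[n]}|S|\hat g(S)^2.
\end{equation}
If $f$ is Boolean, $\delta_if(x)$ equals $f(x)$ when $i$ is pivotal at $x$ and vanishes otherwise. Hence
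\begin{equation}\label{eq:Lf}
\N f=s_f\,f,\qquad|\nabla f|^2=s_f.
\end{equation}
The first identity and Parseval give \eqref{eq:two-moments}.

\subsection{The noise semigroup}

For $\tau>0$, a \emph{$\tau$-noise vector} is a random $h\in\{0,1\}^n$ with independent coordinates, each equal to $1$ with probability $(1-e^{-\tau})/2$. The operator $P_\tau:=e^{-\tau\N}$ satisfies $P_\tau g(x)=\E_h\,g(x\oplus h)$. We need two pointwise estimates. The first is a local form of the noise stability of low-sensitivity functions~\cite{GNSTW2016}.

\begin{lemma}\label{lem:pointwise}
Let $f$ be Boolean and let $h$ be a $\tau$-noise vector. For every $x$,
$$
\PP_h[f(x)\ne f(x\oplus h)]\le\int_0^\tau P_vs_f(x)\,dv.
$$
\end{lemma}

\begin{proof}
The probability equals $\frac12|f(x)-P_\tau f(x)|$, and $f-P_\tau f=\int_0^\tau P_v\N f\,dv$. By \eqref{eq:Lf} and positivity of $P_v$, we have $|P_v\N f|\le P_vs_f$.
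\end{proof}

The second is the standard reverse Poincar\'e inequality.

\begin{lemma}\label{lem:gradient}
If $g:\{0,1\}^n\to[-1,1]$, then $|\nabla P_\tau g|\le(2\tau)^{-1/2}$ pointwise.
\end{lemma}

\begin{proof}
Let $\rho=e^{-\tau}$ and $\xi_i=\chi_{\{i\}}(h)$. Flipping the $i$-th coordinate of $h$ multiplies its probability by $(1-\rho\xi_i)/(1+\rho\xi_i)$. Therefore
$$
\delta_iP_\tau g(x)=\E\left[g(x\oplus h)\frac{\rho\xi_i}{1+\rho\xi_i}\right]
=\frac{\rho}{\sqrt{1-\rho^2}}\,\E\left[g(x\oplus h)\frac{\xi_i-\rho}{\sqrt{1-\rho^2}}\right].
$$
The variables $(\xi_i-\rho)/\sqrt{1-\rho^2}$ are orthonormal. By Bessel's inequality, $|\nabla P_\tau g(x)|^2\le\rho^2/(1-\rho^2)\le1/(2\tau)$.
\end{proof}

\section{Closed walks and the top Fourier coefficient}\label{sec:walks}

\begin{defn}
Let $F:\{0,1\}^k\to\{-1,1\}$. A \emph{double walk} of $F$ is a walk $(z^0,z^1,\dots,z^{2k})$ in $\{0,1\}^k$ in which every edge is pivotal for $F$ and each of the $k$ directions is used exactly twice. A step is \emph{opening} if its direction has not been used before, and \emph{closing} otherwise.
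\end{defn}

A double walk is closed, and it has $k$ opening and $k$ closing steps. Its cyclic shifts and its reversal are again double walks. Reversal keeps the starting vertex and interchanges the opening and closing steps.

\begin{prop}[Walk formula]\label{prop:walks}
For every $F:\{0,1\}^k\to\{-1,1\}$ there are signs $\epsilon(w)\in\{-1,1\}$, indexed by the double walks $w$ of $F$, such that
\begin{equation}\label{eq:walk-formula}
2^kk!\,\widehat F([k])=\sum_w\epsilon(w).
\end{equation}
In particular, if $\widehat F([k])\ne0$, then $F$ has at least $k!$ double walks.
\end{prop}

\begin{proof}
Define operators on real functions on $\{0,1\}^k$ by
$$
(\gamma_i\varphi)(z):=(-1)^{z_1+\cdots+z_{i-1}}\varphi(z\oplus e_i).
$$
They satisfy $\gamma_i^2=\Id$ and $\gamma_i\gamma_j=-\gamma_j\gamma_i$ for $i\ne j$. Hence, for $\theta\in\mathbb R^k$, the operator $\Gamma:=\sum_i\theta_i\gamma_i$ satisfies $\Gamma^2=|\theta|^2\Id$. Let $G$ be multiplication by $F\chi_{[k]}$, so that $G^2=\Id$ and $\tr G=2^k\widehat F([k])$. Put
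$$
A:=\frac{\Gamma-G\Gamma G}2,\qquad B:=\frac{\Gamma+G\Gamma G}2.
$$
Then $GA=-AG$ and
$$
A^2+B^2=\frac{\Gamma^2+G\Gamma^2G}2=|\theta|^2\Id.
$$
For $m\ge1$, anticommutation and cyclicity of the trace give
$$
\tr(GA^{2m})=-\tr(AGA^{2m-1})=-\tr(GA^{2m}),
$$
so this trace vanishes. Expanding $B^{2k}=(|\theta|^2\Id-A^2)^k$, we obtain
\begin{equation}\label{eq:trace}
\tr(GB^{2k})=|\theta|^{2k}\tr G.
\end{equation}

We compare the coefficients of $\theta_1^2\cdots\theta_k^2$ in \eqref{eq:trace}. On the right the coefficient is $k!\tr G$. On the left, write $B=\sum_i\theta_iB_i$ with $B_i=(\gamma_i+G\gamma_iG)/2$. The only possibly nonzero entries of $B_i$ are
$$
B_i(z,z\oplus e_i)=(-1)^{z_1+\cdots+z_{i-1}}\,\frac{1-F(z)F(z\oplus e_i)}2.
$$
Such an entry is $\pm1$ if the edge is pivotal and $0$ otherwise. The coefficient on the left is the sum of $\tr(GB_{i_1}\cdots B_{i_{2k}})$ over all words $(i_1,\dots,i_{2k})$ containing each letter twice. When these traces are expanded, each double walk contributes one term $\pm1$, and all other terms vanish. This proves \eqref{eq:walk-formula}. The last assertion follows because $2^k\widehat F([k])$ is an integer.
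\end{proof}

\begin{remark}
For $\theta=(1,\dots,1)$, the operator $\Gamma$ is the signed adjacency matrix of Huang~\cite{Huang2019}. Identity \eqref{eq:trace} is a finite-dimensional relative of the trace formulas for an index in~\cite{ASS1994,Connes1985}. The additional step here is to keep the weights $\theta_i$ as variables and extract a single coefficient.
\end{remark}

\section{Random parallelepipeds of full degree}\label{sec:para}

Let $f$ be a Boolean function on $\{0,1\}^n$, and let $h$ be a random vector in $\{0,1\}^n$ with an arbitrary distribution. Put
$$
u(y):=\PP_h[f(y)\ne f(y\oplus h)].
$$
Let $x$ be uniform, and let $h_1,\dots,h_k$ be copies of $h$, all independent. For $z\in\{0,1\}^k$, define
\begin{equation}\label{eq:para}
x_z:=x\oplus z_1h_1\oplus\cdots\oplus z_kh_k,\qquad F(z):=f(x_z).
\end{equation}
For each fixed $z$, the point $x_z$ is uniform and independent of $(h_1,\dots,h_k)$.

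\begin{prop}\label{prop:para}
Let $k\ge1$, and let $D>1$ satisfy $D\log D\ge k$. Then
\begin{equation}\label{eq:full-degree}
\PP\bigl[\widehat F([k])\ne0\bigr]\le C^k\,\E\bigl[\min\{1,Du\}^{k/2}\bigr].
\end{equation}
\end{prop}

We first sort points by the size of $u$. If $u(y)>0$, the \emph{type} of $y$ is the least integer $j\ge0$ such that $Du(y)>4^{-j-1}$. Let $\eta_j$ be the measure of the set of points of type $j$. At such a point $\min\{1,Du\}^{k/2}\ge2^{-(j+1)k}$, and so
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_{j\ge0}2^{-jk}\eta_j\le2^k\,\E\bigl[\min\{1,Du\}^{k/2}\bigr].
\end{equation}
If $f(y)\ne f(y\oplus h)$ for some value $h$ of positive probability, then $u$ is positive at both $y$ and $y\oplus h$. The type of this pair is the smaller of the types of its two points. Through the map $z\mapsto x_z$, every pivotal edge of $F$ and each of its endpoints thus has a type.

For $j\ge1$, set $\beta_j:=4^{-j}/D$ and
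$$
p_j(y):=\PP_h\bigl[f(y)\ne f(y\oplus h)\text{ and }\{y,y\oplus h\}\text{ has type }j\bigr].
$$
We claim that
\begin{equation}\label{eq:pj}
p_j(y)\le\beta_j\quad\text{for all }y,\qquad\E[p_j]\le2\beta_j\eta_j.
\end{equation}
Indeed, if $p_j(y)>0$, then $y$ has type at least $j$, so $p_j(y)\le u(y)\le\beta_j$. Also, a pair of type $j$ contains a point of type exactly $j$. Since $(x,x\oplus h)$ and $(x\oplus h,x)$ have the same law, $\E[p_j]\le2\E[u\one_{\{\text{type }j\}}]\le2\beta_j\eta_j$.

Call the parallelepiped \emph{regular} if no point $x_z$ has type $0$ and, for every $j\ge1$, every vertex of $\{0,1\}^k$ lies in at most $2^jD$ pivotal edges of $F$ of type $j$.

\begin{lemma}\label{lem:irregular}
The parallelepiped fails to be regular with probability at most $2\cdot4^k\,\Sigma$.
\end{lemma}

\begin{proof}
The probability that some $x_z$ has type $0$ is at most $2^k\eta_0$. Now fix $j\ge1$ and a vertex $z$, and let $d=\lfloor2^jD\rfloor+1$. Conditionally on $x_z$, the $k$ edges at $z$ are independently pivotal of type $j$, each with probability $p_j(x_z)$. By \eqref{eq:pj}, the probability that at least $d$ of them have this property is at most
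$$
\binom kd\E[p_j^d]\le2^k\cdot2\eta_j\beta_j^d\le2^{k+1}\eta_jD^{-2^jD}\le2^{k+1}\eta_je^{-2^jk}\le2^{k+1}2^{-jk}\eta_j.
$$
A union bound over $z$ and $j$ finishes the proof.
\end{proof}

A double walk of $F$ is \emph{normalized} if
\begin{enumerate}
\item[(a)] its starting vertex has the least type among its vertices, and
\item[(b)] the sum of the types of its opening steps is at least the sum of the types of its closing steps.
\end{enumerate}
Here the type of a step is the type of the edge it traverses. Let $N$ be the number of normalized double walks if the parallelepiped is regular, and let $N=0$ otherwise.

\begin{lemma}\label{lem:count}
We have $\E N\le96^kk!\,\Sigma$.
\end{lemma}

\begin{proof}
To a walk counted by $N$ we attach the following data:
\begin{itemize}
\item its starting vertex $z^0$ and the type $j_0\ge1$ of this vertex;
\item the set $O\subseteq[2k]$ of positions of its opening steps;
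\item the order in which the $k$ directions are opened;
\item the types $j_1,\dots,j_{2k}$ of its steps.
\end{itemize}
By normalization,
\begin{equation}\label{eq:normalized}
j_1,\dots,j_{2k}\ge j_0,\qquad\sum_{l\in O}j_l\ge\sum_{l\in[2k]\setminus O}j_l.
\end{equation}

Fix data satisfying \eqref{eq:normalized}, with $|O|=k$. A walk of length $l\le2k$ starting at $z^0$ is \emph{admissible} if $x_{z^0}$ has type $j_0$ and the following conditions hold for every $1\le m\le l$. Step $m$ traverses a pivotal edge of type $j_m$. If $m\in O$, it uses the next direction in the prescribed order. If $m\notin O$, it uses a direction opened earlier, and the vertex it leaves lies in at most $2^{j_m}D$ pivotal edges of type $j_m$ whose directions were opened earlier. Let $N_l$ be the number of admissible walks of length $l$. By regularity, every walk counted by $N$ with the given data is counted by $N_{2k}$.

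The set of directions opened in the first $l$ steps is determined by the data. The set of admissible walks of length $l$, and the points $x_z$ along them, depend only on $x_{z^0}$ and on the vectors $h_i$ belonging to these directions. We have $\E N_0=\eta_{j_0}$. If $l\notin O$, then
$$
N_l\le2^{j_l}D\,N_{l-1}
$$
by definition. If $l\in O$, the vector $h_i$ of the new direction is independent of $x_{z^0}$ and of the vectors used so far. Conditionally on these, an admissible walk of length $l-1$ ending at $z$ extends with probability $p_{j_l}(x_z)$. Hence \eqref{eq:pj} gives
$$
\E N_l\le4^{-j_l}D^{-1}\,\E N_{l-1}.
$$
There are $k$ steps of each kind, so the powers of $D$ cancel. Using the second condition in \eqref{eq:normalized}, we obtain
$$
\E N_{2k}\le\eta_{j_0}\prod_{l\in O}4^{-j_l}\prod_{l\in[2k]\setminus O}2^{j_l}\le\eta_{j_0}\prod_{l=1}^{2k}2^{-j_l/2}.
$$
The sum of the last product over $j_1,\dots,j_{2k}\ge j_0$ is
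$$
\left(\frac{2^{-j_0/2}}{1-2^{-1/2}}\right)^{2k}\le12^k\,2^{-j_0k}.
$$
There are $2^k$ choices of $z^0$, at most $4^k$ choices of $O$, and $k!$ orders. Summing over these and over $j_0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:para}]
Suppose that the parallelepiped is regular and $\widehat F([k])\ne0$. By Proposition~\ref{prop:walks}, $F$ has at least $k!$ double walks. Cyclic shifts and reversal split them into orbits of size at most $4k$. Each orbit contains a normalized walk: a cyclic shift achieves (a), and then a reversal, if necessary, achieves (b). Hence $N\ge k!/(4k)$. By Markov's inequality and Lemmas~\ref{lem:irregular} and~\ref{lem:count},
$$
\PP\bigl[\widehat F([k])\ne0\bigr]\le\bigl(2\cdot4^k+4k\cdot96^k\bigr)\Sigma.
$$
Together with \eqref{eq:Sigma}, this gives \eqref{eq:full-degree}.
\end{proof}

\section{From parallelepipeds to tails and moments}\label{sec:tails}

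\subsection{Bounding the Fourier tail}

\begin{proof}[Proof of \eqref{eq:tail-upper}]
Set
$$
k=2r+2,\qquad D=\frac{2k}{\log k},\qquad\tau=\frac1t,\qquad\sigma=\frac tD.
$$
Since $\log k\le2\sqrt k$, we have $D\ge\sqrt k$, and therefore $D\log D\ge k$. Also $D\le8\Lambda(r)$. Form the parallelepiped \eqref{eq:para} from $\tau$-noise vectors, and let $\mathcal E$ be the event that $\widehat F([k])\ne0$.

We first bound $\PP[\mathcal E]$. Put $a:=\tau^{-1}\int_0^\tau P_vs_f\,dv$. Lemma~\ref{lem:pointwise} gives $Du\le a/\sigma$. The function
$$
\psi(y):=\begin{cases}y^{r+1},&0\le y\le1,\\(r+1)y-r,&y\ge1\end{cases}
$$
is convex and satisfies $\min\{1,y\}^{r+1}\le\psi(y)\le(r+1)y\min\{1,y\}^r$. Since $a$ is obtained from $s_f$ by a Markov operator preserving the uniform measure, Jensen's inequality gives $\E\psi(a/\sigma)\le\E\psi(s_f/\sigma)$. By Proposition~\ref{prop:para},
\begin{equation}\label{eq:PE}
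\sigma\,\PP[\mathcal E]\le C^k\sigma\,\E\psi(a/\sigma)\le C^k(r+1)\,\E\bigl[s_f\min\{1,s_f/\sigma\}^r\bigr].
\end{equation}

Next, independence of $h_1,\dots,h_k$ gives
$$
(\Id-P_\tau)^kf(x)=\E\Biggl[\sum_{z\in\{0,1\}^k}\chi_{[k]}(z)f(x_z)\Biggm|x\Biggr]=2^k\,\E\bigl[\widehat F([k])\bigm|x\bigr].
$$
We pair this function with $\N f=s_ff$. Since $|\widehat F([k])|\le\one_{\mathcal E}$,
$$
\sum_S|S|\bigl(1-e^{-\tau|S|}\bigr)^k\hat f(S)^2\le2^k\,\E\bigl[s_f(x)\one_{\mathcal E}\bigr]
\le2^k\Bigl(\E\bigl[s_f\one_{\{s_f>\sigma\}}\bigr]+\sigma\,\PP[\mathcal E]\Bigr).
$$
If $|S|\ge t$, then $1-e^{-\tau|S|}\ge1/2$. Combining this with \eqref{eq:PE}, we get
$$
\sum_{|S|\ge t}|S|\hat f(S)^2\le4^k\bigl(1+C^k(r+1)\bigr)\,\E\bigl[s_f\min\{1,Ds_f/t\}^r\bigr].
$$
As $k\le4r$ and $D\le8\Lambda(r)$, this proves \eqref{eq:tail-upper}.
\end{proof}

\subsection{Bounding the sensitivity tail}

For \eqref{eq:tail-lower}, we approximate $f$ on its low levels by a function with a uniformly small gradient. The approximation is a Richardson extrapolation of the semigroup to time zero.

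\begin{lemma}\label{lem:extrapolation}
Let $r\ge1$ and $b_j:=2j-1$. There are real numbers $c_1,\dots,c_r$ such that $M(y):=\sum_{j=1}^rc_je^{-b_j^2y}$ satisfies
$$
\sum_{j=1}^r\frac{|c_j|}{b_j}\le\frac\pi2,\qquad|1-M(y)|\le\min\{1,4ry\}^r\quad(y\ge0).
$$
\end{lemma}

\begin{proof}
Take $c_j:=\prod_{l\le r,\,l\ne j}(1-b_j^2/b_l^2)^{-1}$. These are the values at $0$ of the Lagrange basis polynomials for the nodes $b_1^2,\dots,b_r^2$. The interpolation remainder for $v\mapsto e^{-vy}$, together with $b_1\cdots b_r\le2^rr!$, gives
$$
|1-M(y)|\le\frac{y^r}{r!}\prod_{j=1}^rb_j^2\le(4ry)^r.
$$
Divide Euler's product $\cos(\pi v/2)=\prod_{l\ge1}(1-v^2/b_l^2)$ by its $j$-th factor and let $v\to b_j$. This yields
$$
c_j=(-1)^{j-1}\frac4{\pi b_j}\prod_{l>r}\left(1-\frac{b_j^2}{b_l^2}\right).
$$
Hence $\sum_j|c_j|/b_j\le\frac4\pi\sum_{j\ge1}b_j^{-2}=\pi/2$. Moreover, the terms of $M(y)$ alternate in sign and decrease in absolute value. Thus $0\le M(y)\le4/\pi$, and $|1-M(y)|\le1$.
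\end{proof}

\begin{proof}[Proof of \eqref{eq:tail-lower}]
Let $\tau=5/t$ and $g:=\sum_{j=1}^rc_jP_{b_j^2\tau}f$. By Lemmas~\ref{lem:gradient} and~\ref{lem:extrapolation},
$$
|\nabla g|\le\frac{\pi}{2\sqrt{2\tau}}\le\frac{\sqrt t}2.
$$
At every point where $s_f=|\nabla f|^2\ge t$, we therefore have $s_f\le4|\nabla(f-g)|^2$. Since $\hat g(S)=M(\tau|S|)\hat f(S)$, identity \eqref{eq:energy} gives
$$
\E\bigl[s_f\one_{\{s_f\ge t\}}\bigr]\le4\sum_S|S|\bigl(1-M(\tau|S|)\bigr)^2\hat f(S)^2.
$$
Now apply the second bound in Lemma~\ref{lem:extrapolation}. This completes the proof of Theorem~\ref{thm:tails}.
\end{proof}

\subsection{Moments and applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove \eqref{eq:main-Phi}. The function $\varphi(y):=\Phi(y)/y$ is non-decreasing on $(0,\infty)$ and satisfies $\varphi(\lambda y)\le\lambda^{q-1}\varphi(y)$ for $\lambda\ge1$. In particular it is continuous, so $\varphi(y)=\nu([0,y])$ for a measure $\nu$ on $[0,\infty)$. For a non-negative random variable $Y$,
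\begin{equation}\label{eq:layer}
\E\Phi(Y)=\int\E\bigl[Y\one_{\{Y\ge t\}}\bigr]\,d\nu(t).
\end{equation}
At $t=0$ we interpret the minima in Theorem~\ref{thm:tails} as $1$. Both inequalities then remain true by \eqref{eq:two-moments}.

Let $m=2\lfloor q\rfloor$, so that $(q-1)/m\le1/2$. For $y>0$ and $\lambda\ge1$,
\begin{equation}\label{eq:kernel}
\int y\min\{1,\lambda y/t\}^m\,d\nu(t)=y\int_0^1\varphi\bigl(\lambda yv^{-1/m}\bigr)\,dv\le2\lambda^{q-1}\Phi(y).
\end{equation}
Integrate \eqref{eq:tail-upper}, with $r=m$, against $\nu$. The function $\Lambda$ is increasing, and $1\le\Lambda(m)\le2\Lambda(q)$. Hence \eqref{eq:layer} and \eqref{eq:kernel} give
$$
\E\Phi(|\Sp_f|)\le2C^m\bigl(2\Lambda(q)\bigr)^{q-1}\E\Phi(s_f),
$$
which implies the upper bound because $m\le2q$. Similarly, \eqref{eq:tail-lower} with $r=\lfloor q\rfloor$ gives
\[
\E\Phi(s_f)\le8(20q)^{q-1}\E\Phi(|\Sp_f|)\le(20q)^q\,\E\Phi(|\Sp_f|).\qedhere
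\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
Let $W$ be the left-hand side of \eqref{eq:max}, and let $C_0\ge1$ be the constant in \eqref{eq:tail-upper}. Taking $t=L\smax(f)$ there and dividing by $t$, we find that
$$
W\le\bigl(C_0\Lambda(r)/L\bigr)^r\qquad\text{for every integer }r\ge1.
$$
Put $b=1/(eC_0)$ and $L_0=e^{1/b}$. If $L\ge L_0$, then $bL\log L\ge L$, so $r:=\lfloor bL\log L\rfloor$ satisfies $r\ge\frac12bL\log L$ and $\Lambda(r)\le bL$. Consequently $W\le e^{-r}\le L^{-bL/2}$. If $1\le L\le L_0$, Markov's inequality and \eqref{eq:two-moments} give $W\le1/L\le L^{-L/L_0}$. This proves \eqref{eq:max}. For the last assertion, truncate the Fourier expansion of $f$ at level $L\smax(f)$ with $L=C\log(1/\varepsilon)/\log\log(1/\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:level}]
We use the granularity of Fourier coefficients, as in Tal~\cite{Tal2017}. For $|T|=k$ and $y\in\{0,1\}^{[n]\setminus T}$, the restriction of $f$ determined by $y$ has top coefficient
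$$
c_T(y)=\sum_{S\supseteq T}\hat f(S)\chi_{S\setminus T}(y).
$$
This number lies in $[-1,1]$ and is an integer multiple of $2^{-k}$. By Parseval and Theorem~\ref{thm:main},
$$
\sum_{|T|=k}\PP[c_T\ne0]\le4^k\sum_{|T|=k}\E[c_T^2]=4^k\,\E\binom{|\Sp_f|}k\le\frac{4^k}{k!}\,\E|\Sp_f|^k\le\left(\frac C{\log(k+1)}\right)^k\E[s_f^k].
$$
The first claim follows from $|\hat f(T)|=|\E c_T|\le\PP[c_T\ne0]$.

If $\deg(f')=k$, choose a set $T$ of $k$ free coordinates with $\widehat{f'}(T)\ne0$. Then $c_T=\widehat{f'}(T)\ne0$ for every assignment of the remaining free coordinates. Assign these coordinates uniformly and take a union bound over $T$. This gives $\PP[\deg(f')=k]\le\delta^k\sum_{|T|=k}\PP[c_T\ne0]$, which proves the second claim.
\end{proof}

\section{Sharpness and concluding remarks}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $L\ge4$ be a power of two, and let $H\subseteq\{0,1\}^L$ be the extended Hamming code. It has measure $1/(2L)$ and minimum distance $4$, and all its words have even weight. On $L$ blocks of $L$ bits, define
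$$
f(x^1,\dots,x^L):=2\prod_{j=1}^L\bigl(1-\one_H(x^j)\bigr)-1.
$$
If no block is a codeword, each block contains at most one pivotal coordinate. If exactly one block is a codeword, the pivotal coordinates are those of that block. Otherwise there are none. Thus $\smax(f)=L$. Since codewords have even weight, the top coefficient of $1-\one_H$ is $-1/(2L)$. Hence $f$ has Fourier weight $4(2L)^{-2L}$ on level $L^2$.

Replacing each variable by the parity of $s/L$ new variables multiplies all sensitivities and all Fourier levels by $s/L$. This proves (ii).

For (i), a dictator suffices when $q$ is bounded. For large $q$, take the largest power of two $L$ with $2L\log(2L)\le q$. Then $L\ge c\Lambda(q)$, and the function above satisfies
$$
\bigl\||\Sp_f|\bigr\|_q\ge L^2(2L)^{-2L/q}\ge\frac{L^2}e\ge\frac Le\,\|s_f\|_q.
$$

For (iii), take $g=1-2\cdot\one_H$. The neighbours of codewords make up half of the cube, so $\E[s_g^q]\ge1/2$. On the other hand, $\PP[\Sp_g\ne\emptyset]\le2/L$, and so $\E|\Sp_g|^q\le2L^{q-1}\to0$ as $L\to\infty$.
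\end{proof}

Theorem~\ref{thm:main} turns bounds stated in terms of the spectral sample into bounds in terms of the pivotal set. For instance, Kelman, Kindler, Lifshitz, Minzer and Safra~\cite{KKLMS2020} bound the Fourier entropy of a Boolean function by $C\,\E[|\Sp_f|\log(2+|\Sp_f|)]$. Applying \eqref{eq:main-Phi} with $\Phi(y)=y\log(2+y)$ and $q=2$, we obtain
$$
\sum_{S\subseteq[n]}\hat f(S)^2\log\frac1{\hat f(S)^2}\le C\,\E\bigl[s_f\log(2+s_f)\bigr].
$$
Removing the logarithm on the right is the Fourier entropy--influence conjecture, which our method does not settle.

Finally, we have not determined the best constant in the lower bound of \eqref{eq:main}. Let $K_q$ be the supremum of $\|s_f\|_q/\||\Sp_f|\|_q$ over nonconstant Boolean functions. Theorem~\ref{thm:main} gives $K_q\le20q$. Since the ratio $\smax(f)/\deg(f)$ can be arbitrarily large~\cite{NS1994}, we also have $K_q\to\infty$.

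\begin{ques}
What is the order of growth of $K_q$? In particular, is $K_q=O(\sqrt q)$?
\end{ques}

\end{document}
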